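\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{\textbf{Theorem}}
\newtheorem{lem}{\textbf{Lemma}}
\newtheorem{df}{\textbf{Definition}}
\newtheorem{prop}{\textbf{Proposition}}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ord}{Ord}
\DeclareMathOperator{\val}{val}
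\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Gal}{Gal}
\title{{\bf Supersingular representations of every weight\\ for split $p$-adic groups}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $G$ be a split connected reductive group over a finite extension $F$ of $\Q_p$. We prove that every weight $\sigma$ occurs in an irreducible admissible supersingular mod $p$ representation of $G(F)$. More generally, every character of the Hecke algebra of $\sigma$ is a Hecke eigenvalue. In particular the universal supersingular modules are nonzero, which answers a question of Abe, Henniart, Herzig and Vign\'eras for split $p$-adic groups. Nothing is assumed about $p$, $F$, $\sigma$, or the root system. The proof starts from Hilbert modular forms of very small positive slope, and carries them to a definite group along a chain of endoscopic transfers.
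\footnote{{\it 2020 Mathematics Subject Classification}: 22E50, 11F33, 11F70, 11F72.}
\end{abstract}

\section{Introduction}

Since the work of Barthel and Livn\'e, mod $p$ representations of $p$-adic groups have been studied through their weights and Hecke eigenvalues. These invariants underlie the classification of irreducible admissible representations in terms of supersingular ones \cite{He2,Abe,AHHV}. They are also the language of the weight part of Serre's conjecture. Beyond $\GL_2(\Q_p)$ and its close relatives, however, little is known about the supersingular representations themselves.

Each of them is a quotient of a universal module $\pi(\sigma,\psi)$, obtained from the compact induction of a weight $\sigma$ by specializing its Hecke algebra at a character $\psi$. It is not clear that this module is nonzero. The compact induction is faithful over the Hecke algebra, but it is not finitely generated, so Nakayama's lemma does not apply. Abe, Henniart, Herzig and Vign\'eras ask in \cite[Question 12]{Q} whether $\pi(\sigma,\psi)\neq 0$ for every supersingular $\psi$.

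We show that the answer is yes for all split groups over all $p$-adic fields, and that $\pi(\sigma,\psi)$ even has an irreducible admissible quotient. The closest earlier results known to us are the following.

\begin{itemize}
\item Non-vanishing follows when the compact induction is free over the Hecke algebra, as it is for $\GL_2(F)$ \cite{BL} and for the trivial weight of $\GL_3(F)$ \cite{BO}. For split groups with connected centre, Grosse-Kl\"onne \cite{GK} treats semisimple rank one, one-dimensional weights in rank two, and weights in the closed lowest alcove when $F=\Q_p$. He notes that his criterion already fails for the Steinberg weight of $\PGL_3(\Q_p)$ and the trivial weight of $\PGL_4(\Q_2)$. We need no freeness.

\item Herzig, Kozio\l{} and Vign\'eras \cite{HKV} prove that every $p$-adic reductive group has at least one irreducible admissible supersingular representation. In higher rank their construction does not allow the weight to be prescribed.

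\item Feng, Lee, Li, McDonald and Reddy \cite{F+} prove that $\pi(\sigma,\psi)$ is non-admissible, hence nonzero, for $\GL_n$ over unramified fields, when $n\geq 3$ and $\sigma$ lies deep inside certain alcoves. They use Galois representations attached to mod $p$ forms on unitary groups. Our only Galois representations are two-dimensional, so exceptional groups cause no extra difficulty.
\end{itemize}

Let us fix notation. The field $F$ is a finite extension of $\Q_p$, with integers $\OO$, uniformizer $\varpi$, and residue field $k$ of order $q$. Mod $p$ representations are smooth, with coefficients in $C=\bar{\F}_p$. Let $G$ be a split connected reductive group, with maximal torus $T$, opposite Borel subgroups $B=TU$ and $\bar{B}=T\bar{U}$, roots $\Phi$, and Weyl group $W$. Put $K=G(\OO)$ and $U_0=U(\OO)$. Let $I\subset K$ be the Iwahori subgroup attached to $B$, and $I_1$ its pro-$p$ radical. We write $\Lambda^+$ for the dominant elements of $\Lambda=X_*(T)$, and
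$$
R=C[\Lambda^+]=\bigoplus_{\lambda\in\Lambda^+}Ce^{\lambda},\qquad \n=\bigoplus_{\lambda\text{ not central}}Ce^{\lambda}.
$$
A character of $R$ is {\it supersingular} if it kills the ideal $\n$.

For a representation $J$ of $G(F)$ and a character $\chi$ of $T(k)=I/I_1$, let $J^{I,\chi}$ be the $\chi$-eigenspace of $I$. It is an $R$-module, on which $e^{\lambda}$ acts as
$$
U_t:x\mapsto\sum_{u\in U_0/tU_0t^{-1}}utx,\qquad t=\lambda(\varpi).
$$
Our first result says that $R$ acts faithfully on the supersingular parts of admissible representations, taken together.

\begin{thm}\label{faithful}
Let $\chi$ be a character of $T(k)$, and let $c\in R$ be nonzero. Then there are an admissible representation $J$ of $G(F)$ and a vector $x\in J^{I,\chi}$, killed by a power of $\n$, such that $cx\neq 0$.
\end{thm}

A {\it weight} is an irreducible $C$-representation $\sigma$ of $K$. The Satake transform \cite{He1} identifies $\HH(\sigma)=\End_{G(F)}(\ind_K^{G(F)}\sigma)$ with $R$; we recall the normalization in Section 3. For a character $\psi:R\rightarrow C$, put $\pi(\sigma,\psi)=\ind_K^{G(F)}\sigma\otimes_{R,\psi}C$.

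\begin{thm}\label{main}
For every weight $\sigma$ and every character $\psi$ of $\HH(\sigma)$, the module $\pi(\sigma,\psi)$ has an irreducible admissible quotient. In particular it is nonzero, and every weight occurs in the $K$-socle of an irreducible admissible supersingular representation of $G(F)$.
\end{thm}

The idea is as follows. A supersingular automorphic form in characteristic zero usually gives no control over the weight of its reduction. A form whose $U_t$-eigenvalues have positive but {\it very small} valuation does give such control. Modulo $\varpi$ it looks like a long piece of a curve through a supersingular point of $\mathrm{Spec}\,R$, and at the generic point of that curve one can pass to any desired weight. We construct such forms for $\GL_2$ by potential modularity. We place this $\GL_2$ along a root in which every simple root occurs, and fill up the orthogonal directions with ordinary CM forms. The result is transferred by the trace formula. Summing over all pure inner forms makes the endoscopic side non-negative, so nothing cancels and the transfer can be iterated.

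We obtain non-vanishing from faithfulness, and faithfulness from a Zariski dense supply of classical points. This pattern is due to Emerton \cite{Em3}; see \cite{CS} for its use in the completed cohomology of a definite group.

The question in \cite{Q} is also posed for non-split groups, and for local fields of characteristic $p$. We do not treat those cases.

\section{Hilbert modular forms of small slope}

We identify $\C$ with $\bar{\Q}_p$ once and for all, and write $\val$ for the valuation and $\Nm=\Nm_{F/\Q_p}$. An {\it exponent} of a complex admissible representation is a constituent of its normalized Jacquet module along $U$. The absolute Galois group of a field $L$ is $\Gamma_L$.

Let $L$ be a totally real field with a place $v$ such that $L_v=F$. A cuspidal representation $\pi$ of $\GL_2(\A_L)$ has {\it type} $(\omega,n,\phi)$ if it has parallel weight $2n+2$, its central character $\omega$ has finite order, and $\diag(x,y)\mapsto\omega_v(x)\phi(x/y)$ is an exponent of $\pi_v$. We then put
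$$
a(n,\phi)=q^{1/2}\,\Nm(\varpi)^n\phi(\varpi).
$$
Up to the unit $\omega_v(\varpi)$, this is the integrally normalized eigenvalue of the $U$-operator at $v$.

Let $\ell$ be a prime, and let $\zeta\in\mu_{\ell+1}$ satisfy $\zeta^2\neq1$. We write $\mathrm{sc}(\zeta)$ for the depth zero supercuspidal representation of $\PGL_2(\Q_\ell)$ whose parameter sends a fixed generator of tame inertia to $\diag(\zeta,\zeta^{-1})$. Let $\zeta_3$ be a primitive cube root of unity.

\begin{thm}\label{hilbert}
Let $\eta_0,\phi_0$ be complex characters of $k^{\times}$, and let $\epsilon>0$. There are arbitrarily large primes $\ell\equiv2\pmod 3$ with the following property.

Let $L_0$ be a totally real field with places $v_0,u_0$ whose completions are $F$ and $\Q_\ell$. Let $\omega$ be a Hecke character of $L_0$ of finite order, trivial at $u_0$ and at the real places, with $\omega_{v_0}|_{\OO^\times}=\eta_0$. Then there are a finite totally real extension $L/L_0$, in which $u_0$ and $v_0$ split completely, and a place $v|v_0$, such that for every sufficiently divisible $n>0$ there is a $\pi$ of type $(\omega\circ\Nm_{L/L_0},n,\phi)$ satisfying:
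\begin{itemize}
\item[(1)] $\phi|_{\OO^\times}=\phi_0$ and $0<\val a(n,\phi)<\epsilon$;
\item[(2)] $\pi_u\simeq\mathrm{sc}(\zeta_3)$ for all $u|u_0$.
\end{itemize}
\end{thm}

{\it Proof}. We use Taylor's method \cite{Ta}. Since $\eta_0$ need not be a square, we work with descent data up to sign. A {\it projective descent datum} over a field $L'$, on a polarized Hilbert--Blumenthal abelian variety $A/\bar{L}'$, is a continuous family of isomorphisms ${}^gA\rightarrow A$ for $g\in\Gamma_{L'}$, given up to sign and satisfying the cocycle condition up to sign. It makes $\Gamma_{L'}$ act on the Tate modules of $A$, modulo $\pm1$.

{\it Step 1: A local abelian variety}. Choose $m\geq3$ with $\val(q)/m<\epsilon$. In an imaginary quadratic field in which $p$ splits as $\mathfrak{p}\bar{\mathfrak{p}}$, write $\mathfrak{p}^h=(\alpha_0)$, and let $\alpha$ be a root of
$$
\alpha^{hm}=(\alpha_0\bar{\alpha}_0^{\,m-1})^{[k:\F_p]}.
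$$
This is a Weil $q$-number with slopes $1/m$ and $1-1/m$. We may assume $\val\alpha=\val(q)/m$.

Let $F'=F(\varpi^{1/(q-1)})$, and let $\tau$ generate $\Gal(F'/F)$. Choose a CM field $\K\subset\C$ containing $\alpha$, $\alpha_0$ and $\mu_{2(q-1)}$, whose completions above $p$ contain all conjugates of $F'$ and have sufficiently divisible degree. The primes above $p$ of its maximal real subfield $\K^+$ split in $\K$. By Honda--Tate theory there is an abelian variety $A_0/k$ of dimension $[\K^+:\Q]$, with $\K\subset\End^0(A_0)$ and Frobenius $\alpha$. It has a polarization which induces complex conjugation on $\K$.

Let $D$ be the rational Dieudonn\'e module of $A_0$. The algebra $\K^+\otimes F'$ is a product of fields which $\tau$ permutes freely. Accordingly $D_{F'}$ is a sum of planes, and each plane is a sum of two $\K$-stable lines. Take any $\zeta\in\mu_{2(q-1)}$. Since $(\zeta\otimes\tau)^{q-1}=\pm1$, we can choose a third line in each plane so that the sum $\mathrm{Fil}$ of these lines is stable under $\zeta\otimes\tau$. The polarization form is the trace of an alternating $\K^+$-bilinear form, so $\mathrm{Fil}$ is isotropic.

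The pair $(D,\mathrm{Fil})$ is weakly admissible. It suffices to check this on $\K^+$-stable subobjects, one prime of $\K^+$ at a time. The proper nonzero subobjects are the two slope parts, and they meet $\mathrm{Fil}$ trivially. On the whole space, the Hodge and Newton numbers both equal half the dimension.

By \cite[Corollary 2.2.6]{Ki}, the pair $(D,\mathrm{Fil})$ comes from a $p$-divisible group over $\OO_{F'}$. By Serre--Tate theory and algebraization, $A_0$ lifts up to isogeny, with its polarization and $\K^+$-action, to an abelian scheme $A/\OO_{F'}$. Moreover $\zeta^{\pm1}$ lifts to a quasi-isogeny ${}^\tau A\rightarrow A$ respecting these structures, whose $(q-1)$-fold composite is $\pm1$. Replace the adelic Tate module of $A$ by an $\OO_{\K^+}$-lattice stable under $\Gamma_{F'}$ and this quasi-isogeny. Then $A$ is a Hilbert--Blumenthal abelian variety with a projective descent datum over $F$.

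On prime-to-$p$ Tate modules, inertia acts through powers of $\zeta$, and a Frobenius element of $F'$ acts through $\alpha$. At a prime of $\K^+$ which splits in $\K$, the action is therefore diagonal. The ratio of the two diagonal entries, in a suitable order, is a tame unitary character $\xi$ of $F^\times$ with $\val\xi(\varpi)=\val(\alpha/\bar{\alpha})$. Its value on $\tau$ is $\zeta^{\pm2}$, so we may choose $\zeta$ such that $\xi|_{\OO^\times}=\eta_0\phi_0^2$.

Let $\mathfrak{c}$ be the polarization module of $A$. Its narrow class differs from that of $\mathcal{E}\otimes\OO_{\K^+}$, for any elliptic curve $\mathcal{E}$, by the class of a prime ideal. Replace $\K^+$ by a totally real quadratic extension ramified at that prime, and extend $\K$ and $A$ accordingly. The difference is now a square. Thus there is a fractional ideal $\mathfrak{b}$ such that every $\mathcal{E}\otimes\mathfrak{b}$ is $\mathfrak{c}$-polarized.

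{\it Step 2: Globalization}. Choose a large prime $\ell'$ which splits completely in $\K(\zeta_3)$, and a prime $\fl|\ell'$ of $\K^+$. Let $\ell\neq p$ be any prime with $\ell\equiv2\pmod3$ and $\ell\equiv1\pmod{\ell'}$.

Let $Y$ be the moduli scheme over $\Z[1/\ell']$ of $\mathfrak{c}$-polarized Hilbert--Blumenthal abelian varieties with a basis of their $\fl$-torsion \cite{DP}. These objects have no automorphisms. Let $\Xi$ be the normalizer of the diagonal torus in $\GL_2(\F_{\ell'})$, modulo $\pm1$. It acts on $Y$, and it permutes the geometric components of $Y_\Q$ transitively, through the determinant. Let $V$ be the open subset of the regular representation of $\Xi$ on which the action is free. Then
$$
\mathcal{X}=(Y_\Q\times V)/\Xi
$$
is smooth and geometrically connected. A point of $\mathcal{X}(L')$ gives an abelian variety with a projective descent datum over $L'$, acting on the $\fl$-torsion through $\Xi$. By Hilbert 90, every such datum comes from a point.

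This gives three local points. Over $F$ we take $A$. Over $\mathbb{R}$ we take $\mathcal{E}\otimes\mathfrak{b}$, for any real elliptic curve $\mathcal{E}$. Over $\Q_\ell$ we take $\mathcal{E}\otimes\mathfrak{b}$ for the curve $y^2=x^3+\ell^2$. For this curve, inertia acts with eigenvalues $\zeta_3^{\pm1}$, and Frobenius exchanges the two eigenlines.

Near each of the two non-archimedean points, the projective action on the $\fl$-adic Tate module is constant. Indeed, the $\Xi$-torsor is locally constant by Krasner's lemma. Over a fixed finite extension, nearby points therefore lift to integral points of $Y$ with the same reduction. The descent datum on that reduction is determined by its effect on the level structure.

Moret-Bailly's theorem \cite{MB} says that non-empty open sets of local points of a smooth geometrically connected variety, at finitely many places, can be met simultaneously by a point over a finite extension split at those places. We obtain a totally real $L/L_0$, split at $u_0$ and $v_0$, and a point of $\mathcal{X}(L)$ with the above behaviour at all places over $u_0$, $v_0$ and $\infty$.

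{\it Step 3: Modularity}. By Tate's theorem $H^2(\Gamma_L,\Q/\Z)=0$, the projective action lifts to a representation $r:\Gamma_L\rightarrow\GL_2(\bar{\Q}_{\ell'})$ which agrees with the Tate module on an open subgroup. So $r$ is finitely ramified, totally odd, and potentially semistable with Hodge--Tate weights $\{0,1\}$. Its reduction $\bar{r}$ is irreducible on $\Gamma_{L(\mu_{\ell'})}$, as one sees above $u_0$. It is odd and induced from a character, hence modular. For $\ell'>5$, any $r$ with these properties comes from a Hilbert eigenform of parallel weight two; this is the lifting theorem of Kisin and others, in the form of \cite[Th\'eor\`eme 3.2.2]{BD}. Let $\pi$ be the resulting unitary cuspidal representation, for an isomorphism $\bar{\Q}_{\ell'}\simeq\C$ compatible with $\fl$ and $\K\subset\C$.

Choose $\phi$ with $\phi|_{\OO^\times}=\phi_0$ and $\omega_{v_0}\phi^2=\xi$. Then $\val a(0,\phi)=\val(q)/m$. By local-global compatibility, the components of $\pi$ above $v_0$ are twists of the irreducible principal series with exponent $\omega_{v_0}(x)\phi(x/y)$. The components above $u_0$ are twists of $\mathrm{sc}(\zeta_3)$.

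In particular, the ratio of $\omega\circ\Nm_{L/L_0}$ to the central character of $\pi$ is a square locally above $u_0$, $v_0$ and $\infty$. The obstruction to its being a square globally lies in $\mathrm{Br}(L)[2]$, and it dies over a totally real quadratic extension split above $u_0$ and $v_0$. We pass to that extension and twist by a square root. After a further quadratic twist, $\pi$ has the required central character and exactly the local components just described. Finally we make a totally real solvable base change, split above $u_0$ and $v_0$, after which $[L:\Q]$ is even and $\pi$ has pro-$p$ Iwahori invariants at every place above $p$.

{\it Step 4: Raising the weight}. Transfer $\pi$ to the definite quaternion algebra over $L$ which is split at all finite places. It has finite slope at every place above $p$. Consider overconvergent forms whose weights interpolate $\bigotimes(\mathrm{Sym}^{2n}\otimes\det^{-n})$. We fix the tame level, the central character, the characters of the Iwahori subgroups above $p$, and the cuspidal types above $u_0$. Over a small disc around $n=0$, the forms of bounded slope make up a finite projective module. Its fibres at large integers $n$ consist of classical forms \cite{Buz,Loe}. For $n$ sufficiently divisible, some eigenvalue of the $U$-operator at $v$ on this fibre has the same valuation as that of $\pi$. The corresponding classical form satisfies (1) and (2). $\square$

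We also need ordinary forms, which are easier to come by.

\begin{lem}\label{cm}
Let $L$ and $v$ be as above. Let $Q$ be a non-empty finite set of places with $L_u=\Q_\ell$, where $\ell\neq p$. Let $\omega$ be a Hecke character of finite order, trivial at $Q$ and at the real places. Let $n\geq0$, a character $\phi_0$ of $k^\times$, an element $\bar{a}\in C^\times$, and $\zeta\in\mu_{\ell+1}\smallsetminus\{\pm1\}$ be given. Then there is a $\pi$ of type $(\omega,n,\phi)$ such that $\phi|_{\OO^\times}=\phi_0$, the number $a(n,\phi)$ is a unit lifting $\bar{a}$, and $\pi_u\simeq\mathrm{sc}(\zeta)$ for all $u\in Q$.
\end{lem}

{\it Proof}. Take a quadratic CM extension $L'/L$, split at $v$ and inert at $Q$. Choose a CM type whose embeddings above $v$ all induce the same place of $L'$. There is a Hecke character $\xi$ of $L'$, with infinity type $(z/|z|)^{2n+1}$, whose restriction to $\A_L^\times$ is $\omega\,\omega_{L'/L}$. Its automorphic induction has type $(\omega,n,\phi)$, where $\phi^{-1}$ is either component of $\xi$ above $v$. By the product formula, one of the two choices has $\val\phi(\varpi)=-(n+\frac12)\val q$. For that choice $a(n,\phi)$ is a unit.

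Now multiply $\xi$ by $\xi_1/\xi_1^c$, where $\xi_1$ has finite order and prescribed components above $v$ and $Q$. This changes $\phi$ by an arbitrary character of finite order. At $u\in Q$ it changes $\xi_u$ by an arbitrary character of $L_u'^\times/L_u^\times$. So all the conditions can be met. $\square$

\section{Theorem \ref{faithful} $\Rightarrow$ Theorem \ref{main}}

\subsection{From Iwahori level to a given weight}

Fix $\sigma$, and let $\chi$ be the character of $T(k)$ on the line $\sigma_{\bar{U}(k)}$. Let $\FF$ be the fraction field of $R$. Extend $\chi$ to $\tilde{\chi}:T(F)\rightarrow\FF^\times$ by $\tilde{\chi}(\lambda(\varpi))=e^\lambda$. The unnormalized induction
$$
\Pi=\Ind_{\bar{B}(F)}^{G(F)}\tilde{\chi}
$$
is irreducible over $\FF$, because $\tilde{\chi}\circ\alpha^\vee\neq1$ for every simple root $\alpha$ \cite{Abe,AHHV}. The space $\Hom_K(\sigma,\Pi)$ is a line over $\FF$. The Satake isomorphism $\HH(\sigma)\simeq R\subset\FF$ is given by the action of $\HH(\sigma)$ on this line.

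Let $X=\ind_I^{G(F)}\chi$, with its standard generator $x_0$. It represents the functor $J\mapsto J^{I,\chi}$, so $R$ acts on it, with $e^\lambda x_0=U_{\lambda(\varpi)}x_0$. The next lemma is a variant of Herzig's comparison of compact and parabolic induction \cite[Theorem 3.1]{He2}.

\begin{lem}\label{weight}
There are an $R[G(F)]$-linear map $f:\ind_K^{G(F)}\sigma\rightarrow X$ and a nonzero $c\in R$ such that the image of $f$ contains $cx_0$.
\end{lem}

{\it Proof}. Let $\varphi\in\Pi$ be the function supported on $\bar{B}(F)U_0$ and equal to $1$ on $U_0$. It lies in $\Pi^{I,\chi}$, and $U_t\varphi=\tilde{\chi}(t)\varphi$. Hence $x_0\mapsto\varphi$ defines a surjection $X_\FF=X\otimes_R\FF\rightarrow\Pi$. We claim that it is injective.

Let $g\in G(F)$ and $u\in U_0$. Write $gu=k't'\bar{u}$, with $k'\in K$, $t'\in\Lambda(\varpi)$ and $\bar{u}\in\bar{U}(F)$. As $u$ varies, $t'$ and $\bar{u}$ stay in compact sets. For sufficiently dominant $t\in\Lambda(\varpi)$, we thus have $t^{-1}\bar{u}t\in I_1$ and $gutx_0=k't'tx_0$. Since
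$$
gx_0=\tilde{\chi}(t)^{-1}\sum_u gutx_0,
$$
the subspaces $\FF[K]tx_0$, with $t$ strictly dominant, span $X_\FF$. They form a directed family, since $tx_0$ is a multiple of $tU_{t'}x_0\in\FF[K]tt'x_0$.

The vector $tx_0$ is an eigenvector of $K_t=K\cap tIt^{-1}=\bar{B}(\OO)\cdot tU_0t^{-1}$. So $\FF[K]tx_0$ is spanned by its translates under $K/K_t$. The support of $t\varphi$ is $\bar{B}(F)K_t$, so the images of these translates in $\Pi$ have disjoint supports. This proves the claim.

We now have a nonzero $R[G(F)]$-linear map $\ind_K^{G(F)}\sigma\rightarrow\Pi\simeq X_\FF$. After clearing denominators it comes from a $G(F)$-linear map $f$ with values in $X$. For $r\in R$, the map $fr-rf$ has torsion image and finitely generated source, so a nonzero element of $R$ kills it. As $R$ is a finitely generated algebra, a nonzero multiple of $f$ is $R$-linear. Its image spans the irreducible representation $X_\FF$, and therefore contains a nonzero multiple of $x_0$. $\square$

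\subsection{Hecke eigenvalues}

Apply Theorem \ref{faithful} to the element $c$ of Lemma \ref{weight}, and view $x$ as a map $X\rightarrow J$. Since $cx\neq0$, the composite $x\circ f$ is a nonzero element of the finite-dimensional space $\Hom_K(\sigma,J)$. It is killed by a power of $\n$. Hence this space contains an eigenvector with a supersingular eigenvalue.

A supersingular character of $R$ is the same as a character of the lattice of central cocharacters. That lattice embeds in $\Lambda/\Z\Phi^\vee$. Twisting $J$ by unramified characters of $G(F)$ therefore gives every supersingular eigenvalue.

A general $\psi$ is nonzero exactly on those $e^\lambda$ for which $\lambda$ is central in a certain standard Levi subgroup $M$. It extends to a supersingular character $\psi_M$ of the Hecke algebra of $M$. Let $\bar{P}=M\bar{N}$ contain $\bar{B}$. Choose an admissible representation $J_M$ of $M(F)$ containing the weight $\sigma_{\bar{N}(k)}$ with eigenvalue $\psi_M$. Frobenius reciprocity is compatible with the Satake transform \cite[\S2]{He2}. So the admissible representation $\Ind_{\bar{P}(F)}^{G(F)}J_M$ contains $\sigma$ with eigenvalue $\psi$.

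In all cases $\pi(\sigma,\psi)$ has a nonzero admissible quotient. We finish as in \cite{HKV}. This quotient is finitely generated, so it has an irreducible quotient. Quotients of admissible representations are admissible, because $F$ has characteristic zero. If $\psi$ is supersingular, then so is the irreducible quotient, by \cite{AHHV}. $\square$

\section{Proof of Theorem \ref{faithful}}

\subsection{Reformulation of Theorem \ref{faithful}}

Let $\rho$ and $\rho^\vee$ be the half sums of the positive roots and coroots. The global argument applies to almost simple groups satisfying
\begin{equation}\tag{$*$}
-1\in W\quad\text{and}\quad\rho^\vee\in\Lambda.
\end{equation}

\begin{thm}\label{root}
Let $G$ be almost simple and satisfy $(*)$, and let $\beta$ be a positive short root. For every $\chi$ and every nonzero $c\in R$, there are an admissible $J$ and an $x\in J^{I,\chi}$ with $cx\neq0$, such that $e^\lambda$ acts on $Rx$ invertibly if $\langle\beta,\lambda\rangle=0$, and nilpotently otherwise.
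\end{thm}

(In the simply laced case all roots count as short.)

\begin{lem}
Theorem \ref{root} $\Rightarrow$ Theorem \ref{faithful}.
\end{lem}

{\it Proof}. First let $G$ be almost simple and simply connected. It is the derived group of a standard Levi subgroup $M$ of a group $G'$ satisfying $(*)$, as in the following table, where $m$ is large.
$$
\begin{array}{c|cccccc}
G & A_n,\ D_n & B_n & C_n & E_6,\ E_7,\ E_8 & F_4 & G_2\\ \hline
G' & \mathrm{Spin}_{8m} & \mathrm{Spin}_{8m+1} & \mathrm{PGSp}_{2n+2} & E_8 & F_4 & G_2
\end{array}
$$
The highest short root $\beta$ of $G$ is short in $G'$, and every simple root of $G$ occurs in it. Extend $\chi$ to the maximal torus of $G'$. Choose a dominant cocharacter $z$ of $G'$, central in $M$, such that $e^zc$ lies in the ring $R'$ attached to $G'$. Apply Theorem \ref{root} to $e^zc$.

Let $P=MN$ be the standard parabolic subgroup. The ordinary part $\Ord_PJ$ is an admissible representation of $M(F)$ \cite{Em1,Vi}. It is the union of the finite-dimensional subspaces of $J^{N(\OO)}$ on which the Hecke operators of the dominant central elements of $M(F)$ act invertibly. For $t$ dominant for $G'$, the operator $U_t$ of $M$ on $\Ord_PJ$ agrees with the operator $U_t$ of $G'$. Hence $R'x\subset\Ord_PJ$.

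If $\lambda$ is a nonzero dominant cocharacter of $G$, then $\langle\beta,\lambda\rangle>0$. So $e^\lambda=e^{-z'}e^{\lambda+z'}$, for suitable central $z'$, is nilpotent on $R'x$. Also $cx\neq0$. The invariants in $\Ord_PJ$ of the maximal pro-$p$ subgroup of the connected centre of $M$ contain $x$, and they form an admissible representation of $G(F)$. This proves Theorem \ref{faithful} for $G$.

For a torus the theorem is clear, using characters. It passes to products, since a tensor product over $C$ of faithful modules is faithful. For general $G$ it therefore holds for $\tilde{G}=G_{sc}\times Z(G)^\circ$.

The domain $R$ is integral over the corresponding ring $\tilde{R}$. After replacing $c$ by a nonzero multiple, we may assume $c\in\tilde{R}$. Choose $\tilde{J}$ and $\tilde{x}$ for $c$ and the pullback of $\chi$, with $\tilde{J}$ generated by $\tilde{x}$. The kernel of $\tilde{G}(F)\rightarrow G(F)$ is central and fixes $\tilde{x}$. So $\tilde{J}$ is a representation of the image, which is open of finite index. Let $J$ be its induction to $G(F)$, and put
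$$
x=\sum_t\chi(t)^{-1}t\tilde{x},
$$
where $t$ runs over $T(\OO)$ modulo the image of $\tilde{T}(\OO)$. The map $\tilde{x}\mapsto x$ is injective and $\tilde{R}$-linear, and it takes values in $J^{I,\chi}$. A power of $\n$ lies in $\tilde{\n}R$, so $x$ has the required properties. $\square$

From now on $G$ and $\beta$ are as in Theorem \ref{root}.

\subsection{A chain of endoscopic groups}

Put $\Phi_0=\Phi$ and $\beta_1=\beta$. Given $\beta_i$, let $\Phi_i=\Phi_{i-1}\cap\beta_i^\perp$. Choose a positive root $\beta_{i+1}\in\Phi_i$ which is short in its irreducible component.

The stabilizer of a vector in a Weyl group is generated by the reflections fixing it. Applying this to $-s_{\beta_i}$, we see inductively that $W(\Phi_i)$ contains an element acting as $-1$ on $\langle\beta_1,\ldots,\beta_i\rangle^\perp$. So the process ends with an orthogonal basis $\beta_1,\ldots,\beta_r$ of $X^*(T)_\Q$. Let $G_i$ be the split semisimple group with maximal torus $T$ and roots
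$$
\{\pm\beta_1,\ldots,\pm\beta_i\}\cup\Phi_i.
$$
Its Weyl group contains $-1$, and we give it the positive roots inherited from $\Phi$.

For a root $\alpha\neq\pm\beta_i$ of $G_{i-1}$ we have $\langle\beta_i,\alpha^\vee\rangle\in\{0,\pm1\}$. Hence
$$
\hat{G}_i=Z_{\hat{G}_{i-1}}(s_i)^\circ,\qquad s_i=\beta_i(-1)\in\hat{T}[2].
$$
Thus $G_i$ is a split elliptic endoscopic group of $G_{i-1}$, and the inclusion of dual groups is an $L$-embedding. The last group $G_r$ is a central quotient of $\SL_2^r$.

Put $\rho_r=\frac12\sum\beta_i$. All lifts of $-1\in W$ to $\hat{G}$ have the same square, namely $(2\rho)(-1)$. Taking a lift in $\hat{G}_r$ shows that $\rho-\rho_r\in X^*(T)$.

\subsection{Discrete packets}

In this subsection and the next, $G$ stands for any of the groups $G_i$. Let $L$ be totally real, and let $Q$ be a non-empty finite set of places with $L_u=\Q_\ell$. We take $\ell\neq p$ large enough for the results of \cite{DR,Ka1} to apply to all the $G_i$. Let $S$ be the union of $Q$ and the real places.

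A parameter $\varphi_w:W_{L_w}\rightarrow\hat{G}$, for $w\in S$, will be called {\it regular} in the following cases.
\begin{itemize}
\item The place $w$ is real, and $\varphi_w(z)=(z/\bar{z})^\mu\in\hat{T}$ on $\C^\times$, with $|\langle\mu,\alpha^\vee\rangle|\geq2$ for all roots $\alpha$.
\item The place $w$ is in $Q$, the parameter is tame, the centralizer of the image of inertia is $\hat{T}$, and Frobenius acts on $\hat{T}$ by inversion.
\end{itemize}
In both cases the centralizer of $\varphi_w$ is $\hat{T}[2]$. For $z\in H^1(L_w,G)$, let $G_z$ be the corresponding pure inner form and $e(z)$ its Kottwitz sign. Let $D_G$ be the Weyl discriminant. We use three known facts.

{\bf (P1)} The characters $a$ of $\hat{T}[2]$ index the pairs $(z_a,\pi_a)$, where $\pi_a$ is a member of the packet of $\varphi_w$ on $G_{z_a}(L_w)$. At a real place these are all the discrete series with infinitesimal character $\mu$. At a place in $Q$ they are the depth zero supercuspidal representations of \cite{DR}.

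{\bf (P2)} Each $\pi_a$ has a pseudo-coefficient; at $Q$ we take a matrix coefficient. Its orbital integral at a strongly regular $\gamma$, with centralizer $T_\gamma$, is $\vol(T_\gamma(L_w))^{-1}\overline{\Theta_{\pi_a}(\gamma)}$ if $\gamma$ is elliptic, and $0$ otherwise \cite{CD,Ar2}. It has trace $1$ on $\pi_a$, and trace $0$ on every other irreducible unitary representation. At real places this last statement uses \cite{SR}: by the bound on $\mu$, every irreducible unitary representation with infinitesimal character $\mu$ is in the discrete series.

{\bf (P3)} Suppose that $s\in\hat{T}[2]$ and that $\varphi_w$ factors through $\hat{H}=Z_{\hat{G}}(s)^\circ$. Let $S\Theta^H$ be the stable character of its packet on the split group $H$. Then, for strongly regular $\gamma\in G_z(L_w)$,
$$
e(z)|D_G(\gamma)|^{1/2}\sum_{z_a=z}a(s)\Theta_{\pi_a}(\gamma)=\sum_{\gamma_H}\Delta_w(\gamma_H,\gamma)|D_H(\gamma_H)|^{1/2}S\Theta^H(\gamma_H).
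$$
At real places this is due to Shelstad \cite{Sh}; for this form see \cite[Proposition 5.10]{Ka2} or \cite{AK}. At $Q$ it is the main theorem of \cite{Ka1}. The case $s=1$ says that the stable character is constant on stable classes, across all pure inner forms.

Here $\Delta_w$ is the transfer factor of \cite{LS} without the term $\Delta_{IV}$, so its nonzero values have absolute value $1$. On $G(L_w)$ it is normalized by a pinning over $\Z$. For $\gamma\in G(L_w)$, the rational classes stably conjugate to $\gamma$ in all pure inner forms are the $\gamma_c$ with $c\in H^1(L_w,T_\gamma)$, and
$$
\Delta_w(\gamma_H,\gamma_c)=\Delta_w(\gamma_H,\gamma)\langle c,s\rangle.
$$

A test function at $w$ will mean a collection of test functions, one on each pure inner form. Let $f_{w,a}$ be $e(z_a)$ times the pseudo-coefficient of $\pi_a$, extended by zero to the other forms. For $s\in\hat{T}[2]$, put
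$$
f_w^s=\sum_a a(s)f_{w,a}.
$$
For strongly regular $\gamma\in G(L_w)$ and $\kappa\in\hat{T}_\gamma^{\Gamma_{L_w}}$, put
$$
O_\gamma^\kappa(f_w)=|D_G(\gamma)|^{1/2}\sum_{c\in H^1(L_w,T_\gamma)}\langle c,\kappa\rangle\,O_{\gamma_c}(f_w).
$$
By stability, $O^\kappa_\gamma(f_w^1)=0$ unless $\kappa=1$.

\subsection{The trace formula, summed over pure inner forms}

Let $\Sigma$ be a non-empty finite set of finite places, disjoint from $Q$. We assume that it contains the places above $p$, and that the fundamental lemma holds outside $S\cup\Sigma$ for each pair $(G_{i-1},G_i)$. We also assume that no non-trivial everywhere unramified extension of $L$ of degree at most $|W(\Phi)|$ splits at all places of $\Sigma$. Every large enough $\Sigma$ has these properties. Put $T_\Sigma=\prod_{w\in\Sigma}T(L_w)$.

\begin{df}
Let $\varphi=(\varphi_w)_{w\in S}$ be regular, let $a=(a_w)_{w\in S}$, and let $\theta$ be a smooth character of $T_\Sigma$. Put
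$$
m_G(a,\theta)=\sum_z\sum_\pi m(\pi)\,[r_U(\pi_\Sigma):\theta].
$$
Here $z\in H^1(L,G)$ equals $z_{a_w}$ at $w\in S$ and is trivial at all other places. The representation $\pi$ is cuspidal on $G_z(\A_L)$, of multiplicity $m(\pi)$. It satisfies $\pi_w\simeq\pi_{a_w}$ for $w\in S$, and $\pi_w^{G(\OO_w)}\neq0$ for $w\notin S\cup\Sigma$. Finally, $r_U$ is the normalized Jacquet functor. We call $(\varphi,\theta)$ \underline{automorphic} for $G$ if $m_G(a,\theta)>0$ for some $a$.
\end{df}

Fix a $W(\Phi)$-stable compact open subgroup $T^\circ=\prod T_w^\circ$ of $T_\Sigma$, and give it volume one. Let $t\in T_\Sigma$ have strictly dominant valuation at every place. Conjugation $G/T\times tT^\circ\rightarrow G$ is then an open embedding on points. So there is a function $f_{\Sigma,t}$ on the split form, supported on the conjugates of $tT^\circ$, whose normalized orbital integrals equal $1$ on $tT^\circ$. By the Weyl integration formula and Casselman's theorem \cite{Cas},
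$$
\tr\pi_\Sigma(f_{\Sigma,t})=\sum_{\theta|_{T^\circ}=1}[r_U(\pi_\Sigma):\theta]\,\theta(t).
$$
Outside $S\cup\Sigma$ we always use the unit of the spherical Hecke algebra on the split form. For $f=f_S\otimes f_{\Sigma,t}$, put
$$
I_G(f)=\sum_{z\in H^1(L,G)}\tr\big(f\mid L^2_{\mathrm{cusp}}(G_z(L)\backslash G_z(\A_L))\big).
$$
Only finitely many $z$ contribute. By (P2) and the product formula for the signs $e(z)$ \cite{Ko1},
\begin{equation}\label{spec}
I_G\Big(\bigotimes_{w\in S}f_{w,a_w}\otimes f_{\Sigma,t}\Big)=\sum_{\theta|_{T^\circ}=1}m_G(a,\theta)\,\theta(t).
\end{equation}
The sum is finite, since the infinitesimal character is fixed and the level is bounded. The strictly dominant $t$ form a semigroup which generates $T_\Sigma$. Hence distinct characters $\theta$ are linearly independent as functions of $t$.

\begin{lem}\label{geom}
If each $f_w$, for $w\in S$, is a linear combination of pseudo-coefficients as in {\rm (P2)}, then
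$$
I_G(f)=\sum_\gamma\ \sum_{\kappa\in\hat{T}_\gamma^{\Gamma_L}}\ \prod_wO_\gamma^\kappa(f_w).
$$
Here $\gamma$ runs over the stable classes of strongly regular elliptic elements of $G(L)$, and $T_\gamma$ has its Tamagawa measure.
\end{lem}

{\it Proof}. On each $G_z$, the function $f$ is cuspidal at two places and a supercusp form at one of them. At $\Sigma$ it has strongly regular support. The simple trace formula \cite[Theorem 7.1]{Ar1} gives its cuspidal trace as $\sum\tau(T_{\gamma'})O_{\gamma'}(f)$, summed over the strongly regular elliptic classes $\gamma'$ in $G_z(L)$.

The pairs $(z,\gamma')$ in the stable class of $\gamma$ are indexed by $H^1(L,T_\gamma)$. By Tate--Nakayama duality, the image of this group in $\bigoplus_wH^1(L_w,T_\gamma)$ is the annihilator of the finite group $\hat{T}_\gamma^{\Gamma_L}$. By Ono's formula, the kernel has order $|\hat{T}_\gamma^{\Gamma_L}|/\tau(T_\gamma)$. Fourier inversion gives the result, as in \cite[\S9]{Ko2}, since $\prod_w|D_G(\gamma)|_w=1$. $\square$

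\begin{prop}\label{transfer}
Let $G=G_{i-1}$ and $H=G_i$. If $(\varphi,\theta)$ is automorphic for $H$, and $\varphi$ is regular for $G$, then $(\varphi,\theta)$ is automorphic for $G$.
\end{prop}

{\it Proof}. Write $s=s_i$. Let $W_s$ be its stabilizer in $W_G$, and put $\Omega=W_s/W_H$. Choose $T^\circ\subset\ker\theta$. On $G$ we take
$$
f=\bigotimes_{w\in S}f_w^s\otimes f_{\Sigma,t}.
$$
We define a function $f'$ on $H$ as follows. The group $\Omega$ acts on $H$ by pinned automorphisms. For $w\in S$, let $f_w'$ be the sum of the $\Omega$-translates of the function $f_w^{H,1}$ attached to $\varphi_w$ on $H$. At $\Sigma$, let $f'_\Sigma=\sum_xf^H_{\Sigma,xt}$, where $x\in W_G^\Sigma$ runs over the elements for which $xt$ is dominant for $H$. This set of $x$ does not depend on $t$. We claim that
\begin{equation}\label{compare}
I_G(f)=|\Omega|^{-1}I_H(f').
\end{equation}

A strongly regular stable class $\gamma$ is the same as a Galois-stable free $W_G$-orbit of points $y\in T(\bar{L})$. The choice of $y$ identifies $\hat{T}_\gamma$ with $\hat{T}$, and Galois then acts through a homomorphism $b_y:\Gamma_L\rightarrow W_G$. The pairs $(\gamma,\kappa)$ are thus the $W_G$-orbits of pairs $(y,\kappa)$, with $\kappa$ fixed by $b_y$. The point $y$ defines a stable class of $H$ exactly when $b_y$ takes values in $W_H$; we then call $y$ {\it $H$-rational}. The same language applies locally.

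An element $x\in\Omega$ is induced by conjugation by an element of $Z_{\hat{G}}(s)$. All Galois actions on the dual groups are trivial, so $x$ is an automorphism of the endoscopic datum together with its $L$-embedding. Therefore $\Delta_w(xy,\gamma)=\Delta_w(y,\gamma)$.

We now compare orbital integrals, place by place.

\begin{itemize}
\item Let $w\in S$. Insert (P2) and (P3) into the definition of $O_\gamma^\kappa(f_w^s)$, and use orthogonality of characters on $H^1(L_w,T_\gamma)$. The result is zero unless $(\gamma,\kappa)$ is represented by a pair $(y,s)$ with $y$ locally $H$-rational. In that case
\begin{equation}\label{match}
\Delta_w(y,\gamma)\,O_\gamma^s(f_w)=O_y^1(f'_w).
\end{equation}
Indeed, the surviving terms of (P3) are the $xy$ with $x\in\Omega$. Each contributes $|H^1(L_w,T_\gamma)|\vol(T_\gamma(L_w))^{-1}|D_H(xy)|^{1/2}\,\overline{S\Theta^H(xy)}$, and this equals $O^1_{xy}(f_w^{H,1})$.

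\item Let $w\in\Sigma$. Both sides of (\ref{match}) vanish unless $T_\gamma$ is split at $w$. If it is split, then $\Delta_w(y,\gamma)=1$, and (\ref{match}) holds by construction.

\item Let $w\notin S\cup\Sigma$. The $\kappa$-orbital integral of the unit vanishes if the endoscopic group attached to $(T_\gamma,\kappa)$ is ramified at $w$ \cite[Proposition 7.5]{Ko2}. For $H$-rational $y$, the identity (\ref{match}) is the fundamental lemma \cite{Ngo,Wa1,Wa2}.
\end{itemize}

By the first point, a pair $(\gamma,\kappa)$ contributing to $I_G(f)$ has a representative $(y,s)$. The composite of $b_y$ with $W_s\rightarrow\Omega$ is trivial at the places of $S\cup\Sigma$, and unramified elsewhere. By the choice of $\Sigma$ it is trivial, so $y$ is $H$-rational. Each such pair $(\gamma,\kappa)$ arises from exactly $|\Omega|$ stable classes of $H$.

On the side of $H$, only $\kappa=1$ contributes, because of the places in $Q$. Only classes which are strongly regular for $G$ contribute, because of $\Sigma$. Now (\ref{compare}) follows from Lemma \ref{geom}, the identity (\ref{match}), and the product formula $\prod_w\Delta_w(y,\gamma)=1$ \cite[\S6.4]{LS}.

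Finally we expand both sides of (\ref{compare}) spectrally. For $w\in S$, the function $f'_w$ is a sum of pseudo-coefficients as in (P2), each multiplied by its Kottwitz sign. So (\ref{spec}) gives
$$
\sum_{\theta'}\Big(\sum_a\prod_{w\in S}a_w(s)\cdot m_G(a,\theta')\Big)\theta'(t)=|\Omega|^{-1}\sum_x\sum_{\theta'}m'(\theta')\,\theta'(xt),
$$
where $m'(\theta')\geq\sum_am_H(a,\theta')\geq0$. All coefficients on the right are non-negative, and the term with $x=1$ and $\theta'=\theta$ is positive. Hence $\theta$ occurs on the left. $\square$

\subsection{Passing to a definite group}

We return to $G=G_0$.

\begin{prop}\label{definite}
If $(\varphi,\theta)$ is automorphic for $G$, then $m_G(a,\theta)>0$ for some $a$ such that $G_{z_{a_w}}(\mathbb{R})$ is compact at every real place $w$.
\end{prop}

{\it Proof}. Take $f_u=f_u^1$ for $u\in Q$, and $f_w=f_{w,a_w}$ at the real places. Then only $\kappa=1$ contributes in Lemma \ref{geom}. At a real place, $O^1_\gamma(f_{w,a_w})$ does not depend on $a_w$. Indeed it vanishes unless $\gamma$ is elliptic. For elliptic $\gamma$, Harish-Chandra's formula shows that the sum of $e(z_a)\Theta_{\pi_a}$ over the rational classes in the stable class of $\gamma$ is a fixed sign times the Weyl character of infinitesimal character $\mu$.

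By (\ref{spec}), the sum of $m_G(a,\theta)$ over $(a_u)_{u\in Q}$ is therefore independent of the components of $a$ at the real places. It remains to see that the compact form is a pure inner form of $G$. By $(*)$, the element $\rho^\vee(-1)$ defines a cocycle in a maximal torus of the compact form. The twist by this cocycle is quasi-split, and it is split because $-1\in W$. $\square$

\subsection{Zariski density of points of small slope}

Fix $\chi$ and $c=\sum c_\lambda e^\lambda\neq0$, and a strictly dominant $t_0=\lambda_0(\varpi)$. Brackets will denote Teichm\"uller lifts. For a character $\delta$ of $T(F)$, write $\delta(c)=\sum[c_\lambda]\,\delta(\lambda(\varpi))$.

\begin{prop}\label{points}
There are a totally real field $L$ with a place $v$ such that $L_v=F$, an inner form $\mathbf{G}$ of $G$ over $L$, compact at infinity and split above $p$, and an automorphic representation $\pi$ of $\mathbf{G}$, with the following properties. At every real place, $\pi$ is the algebraic representation of one and the same highest weight $\xi$. The representation $\pi_v$ has a tame exponent $\theta_v$ such that $\delta=(\Nm\circ\xi)\,\delta_B^{-1/2}\theta_v$ satisfies:
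\begin{itemize}
\item[(a)] $\delta\equiv[\chi]\pmod p$ on $T(\OO)$;
\item[(b)] $\val\delta(\lambda(\varpi))=\epsilon_1\langle\beta,\lambda\rangle$ for all $\lambda$, with some $\epsilon_1>0$;
\item[(c)] $\val\delta(c)+\val\delta(t_0)<\val\varpi$.
\end{itemize}
\end{prop}

{\it Proof}. We first choose the local data. Put $\varepsilon(x)=\Nm(x)|x|_F\in\Z_p^\times$. Let $\eta$ generate the group of complex characters of $k^\times$. Choose $\nu\in X^*(T)$ such that
$$
[\chi]\equiv(\eta\circ\nu)\cdot\big(\varepsilon\circ(\rho_r-\rho)\big)\pmod p\qquad\text{on }T(\OO).
$$
Write $\nu=\frac12\sum e_i\beta_i$, with $e_i=\langle\nu,\beta_i^\vee\rangle\in\Z$. Then $\nu_0=\frac12\sum_{e_i\text{ odd}}\beta_i$ also lies in $X^*(T)$.

Consider the polynomial
$$
P(X_1,\ldots,X_r)=\sum_\lambda[c_\lambda]\,\varepsilon(\varpi)^{\langle\rho_r-\rho,\lambda\rangle}\prod_iX_i^{\langle\beta_i,\lambda\rangle}.
$$
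Distinct $\lambda$ give distinct monomials, so its nonzero coefficients are units. Write $P=X_1^d(P_0+X_1P_1)$, where $P_0$ is a nonzero polynomial in $X_2,\ldots,X_r$. Choose $\bar{a}_2,\ldots,\bar{a}_r\in C^\times$ at which the reduction of $P_0$ does not vanish. Choose $\epsilon>0$ with
$$
(d+\langle\beta,\lambda_0\rangle)\,\epsilon<\val\varpi.
$$

Let $\ell$ be a large prime given by Theorem \ref{hilbert}, for $\phi_0=\eta^{\lfloor e_1/2\rfloor}$, and for $\eta_0=\eta$ or $1$ according as $e_1$ is odd or even. We claim that there are $z_2,\ldots,z_r\in\mu_{\ell+1}$ such that
$$
g=\beta_1(\zeta_3)\beta_2(z_2)\cdots\beta_r(z_r)\in\hat{T}
$$
has trivial stabilizer in $W$. An element of $W$ which fixes $g$ for all $(z_i)\in\G_m^{r-1}$ fixes $\beta_2,\ldots,\beta_r$, so it is $1$ or $s_{\beta_1}$. The latter is excluded, since the cocharacter $\beta_1$ has kernel of order at most two. The bad $(z_i)$ thus form a proper closed subset, which cannot contain $\mu_{\ell+1}^{r-1}$ when $\ell$ is large. This proves the claim. Note that $z_i^2\neq1$, since $s_{\beta_i}$ does not fix $g$.

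Next we choose the Hilbert modular forms. Take $L_0$, $v_0$ and $u_0$ as in Theorem \ref{hilbert}. Let $\omega$ be a Hecke character of finite order, trivial at $u_0$ and at the real places, with $\omega_{v_0}|_{\OO^\times}=\eta$ and $\omega_{v_0}(\varpi)=1$. Put $\omega_i=\omega$ if $e_i$ is odd, and $\omega_i=1$ otherwise. We keep these names after base change. Let $n$ be large and sufficiently divisible, in particular by $p-1$, and put $n_i=n\langle\rho,\beta_i^\vee\rangle>0$.

Theorem \ref{hilbert} and Lemma \ref{cm} give a field $L$ and cuspidal representations $\pi_i$ of type $(\omega_i,n_i,\phi_i)$, with $\phi_i|_{\OO^\times}=\eta^{\lfloor e_i/2\rfloor}$. Writing $a_i=a(n_i,\phi_i)$, and $Q$ for the set of places above $u_0$, we have:
\begin{itemize}
\item $0<\val a_1<\epsilon$, and $\pi_{1,u}\simeq\mathrm{sc}(\zeta_3)$ for $u\in Q$;
\item for $i\geq2$, the number $a_i$ is a unit lifting $\bar{a}_i$, and $\pi_{i,u}\simeq\mathrm{sc}(z_i)$ for $u\in Q$.
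\end{itemize}
After a totally real solvable base change, split above $u_0$ and $v_0$, no $\pi_i$ is supercuspidal at a place outside $Q$.

We now pass to $G_r$. Let $Z'\subset\G_m^r$ be the split subtorus on which the product of the coordinates with $e_i$ odd equals $1$. Then $\boxtimes\pi_i$ is a cuspidal representation of $\mathcal{G}=\GL_2^r/Z'$. The kernel of $\SL_2^r\rightarrow G_r$ lies in $Z'$, because $\nu_0\in X^*(T)$. So there is a homomorphism $j:G_r\rightarrow\mathcal{G}$.

Pulling back cusp forms along $j$, we find a cuspidal representation $\pi'$ of $G_r$ whose local components are constituents of $(\boxtimes\pi_{i,w})\circ j$. At a finite place these constituents are conjugate under the diagonal torus of $\mathcal{G}(L_w)$, so they all have the same exponents. Hence $\pi'_w$ has an exponent at every finite $w\notin Q$, and $\pi'_v$ has the exponent
$$
\theta_v=(\omega_v\circ\nu_0)\prod_i\phi_i\circ\beta_i.
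$$
Choose $\Sigma$ as in 4.4, so large that $\pi'$ is spherical outside $S\cup\Sigma$. Complete $\theta_v$ to an exponent $\theta$ of $\pi'_\Sigma$.

At a real place, $\pi'$ is a discrete series with infinitesimal character
$$
\mu=\rho_r+\sum n_i\beta_i=\rho_r+2n\rho.
$$
For large $n$ we have $\langle\mu,\alpha^\vee\rangle\geq2$ for every positive $\alpha\in\Phi$. At $u\in Q$, Mackey theory shows that $\pi'_u$ is compactly induced from the cuspidal Deligne--Lusztig representation corresponding to $g$. So it lies in the packet of the parameter which sends the generator of tame inertia to $g$ and Frobenius to a lift of $-1$ \cite[\S4]{DR}.

We have found a pair $(\varphi,\theta)$ which is automorphic for $G_r$, and $\varphi$ is regular for every $G_i$. Apply Proposition \ref{transfer} $r$ times, and then Proposition \ref{definite}. This gives $\mathbf{G}$ and $\pi$, with $\xi=\mu-\rho$.

It remains to compute $\delta$. From $\xi=(\rho_r-\rho)+\sum n_i\beta_i$ we get
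$$
\delta=\big(\varepsilon\circ(\rho_r-\rho)\big)\cdot(\omega_v\circ\nu_0)\cdot\prod_i\big(\Nm^{n_i}\,|\cdot|_F^{-1/2}\,\phi_i\big)\circ\beta_i.
$$
Since $p-1$ divides $n_i$, this gives (a). Evaluating at $\lambda(\varpi)$ gives (b), with $\epsilon_1=\val a_1$. It also gives $\delta(c)=P(a_1,\ldots,a_r)$, which has valuation $d\epsilon_1$. So (c) holds by the choice of $\epsilon$. $\square$

\subsection{Non-vanishing modulo $\varpi$}

We can now prove Theorem \ref{root}. We use the standard realization of classical forms as locally algebraic vectors in the completed cohomology of $\mathbf{G}$ \cite[\S3.2]{Em2}.

Let $V$ be the tensor product, over all embeddings $L\hookrightarrow\bar{\Q}_p$, of the representations of highest weight $\xi$. Write $V=V_v\otimes V^v$, where $V_v$ collects the embeddings inducing $v$. Since $-1\in W$, each factor is self-dual, with lowest weight $-\xi$. We work over a large finite extension $E$ of the maximal unramified extension of $\Q_p$. We give $V$ the norm defined by a Weyl lattice in each factor. By $\varpi\in E$ we mean any conjugate of $\varpi$.

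Consider the functions
$$
h:\mathbf{G}(L)\backslash\mathbf{G}(\A_L^\infty)\longrightarrow V
$$
which are smooth for the action $(g'\cdot h)(g)=g'_p\,h(gg')$. The finite part of $\pi$ embeds in this space. Fix a small compact open subgroup $K^v$ away from $v$, which preserves the norm on $V^v$ and has nonzero invariants in $\pi$.

By Casselman's canonical lifting, the exponent $\theta_v$ gives a nonzero $K^v$-invariant function $h$. The group $I$ acts on $h$ through $\theta_v|_{T(\OO)}$, and $U_th=\delta_B^{-1/2}(t)\theta_v(t)h$ for dominant $t$. With $t^\natural=\Nm(\xi(t))\,t\in\End(V_v)$, this reads
\begin{equation}\label{eigen}
\delta(t)h(g)=\sum_{u\in U_0/tU_0t^{-1}}u\,t^\natural\,h(gut).
\end{equation}
The domain of $h$ is compact, so we can scale $h$ to have sup-norm $1$.

Let $\mathrm{pr}:V\rightarrow V^v$ be the coefficient of the lowest weight vector of $V_v$, and put $\tilde{x}=\mathrm{pr}\circ h$. The map $\mathrm{pr}$ is invariant under $U(F)$ and under $t^\natural$. Hence $\tilde{x}$ is invariant under right translation by $U_0$. For the action by right translation, (\ref{eigen}) gives
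$$
U_t\tilde{x}=\delta(t)\tilde{x}.
$$
Modulo $\varpi$, the group $I$ acts on $\tilde{x}$ through $\delta|_{T(\OO)}$, which equals $\chi$ by (a).

Since $t_0$ is strictly dominant, $t_0^\natural$ is congruent modulo $\varpi$ to the projection onto the lowest weight line. So (\ref{eigen}) gives $|\delta(t_0)|\leq\max(\|\tilde{x}\|,|\varpi|)$. By (c) we have $|\delta(t_0)|>|\varpi|$, and therefore $\|\tilde{x}\|\geq|\delta(t_0)|$. Using (c) again,
\begin{equation}\label{nonzero}
\|\delta(c)\tilde{x}\|>|\varpi|.
\end{equation}

The ring $\OO_E/\varpi$ is a finite-dimensional local $C$-algebra. Let $\bar{V}^v$ be the reduction modulo $\varpi$ of the unit ball of $V^v$. Let $J$ be the space of locally constant functions
$$
y:\mathbf{G}(L)\backslash\mathbf{G}(\A_L^\infty)\longrightarrow\bar{V}^v,\qquad y(gk')=(k'_p)^{-1}y(g)\quad(k'\in K^v).
$$
Under right translation, $J$ is a smooth $C$-representation of $G(F)$. It is admissible, because $\mathbf{G}$ has finite class sets.

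The reduction $x$ of $\tilde{x}$ lies in $J^{I,\chi}$, and $e^\lambda$ acts on $Rx$ as the scalar $\delta(\lambda(\varpi))\in\OO_E/\varpi$. By (b), this scalar is a unit if $\langle\beta,\lambda\rangle=0$, and nilpotent otherwise. Finally $cx\neq0$, by (\ref{nonzero}). This proves Theorem \ref{root}, and with it Theorems \ref{faithful} and \ref{main}. $\square$

\end{document}
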